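# Mapping stacks into higher Artin stacks: algebraicity and GAGA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the quasi-separated complex Artin $n$-stacks $Y$ such that $\mathbf{Map}(X,Y)$ is an Artin stack for every proper $X$, and those such that it always commutes with analytification. The two classes coincide: $\pi_1$ must be affine, and $\pi_i$ must have unipotent identity component for $i\ge2$. The positive results extend to quasi-excellent bases and to non-archimedean fields. This proves two conjectures made by Simpson in 1996. It extends the Hall–Rydh algebraicity theorem to higher targets and, for proper Deligne–Mumford sources, removes the Tannakian and representability hypotheses from the Holstein–Porta analytification theorem.

## 1. Introduction

Let $X$ be a proper scheme and $Y$ an Artin $n$-stack. Is $\mathbf{Map}(X,Y)$ an Artin stack? Is its analytification the stack of analytic maps $X^{an}\to Y^{an}$?

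### Previous results

For 1-stacks $Y$, algebraicity was proved under various hypotheses in [O1, HLP, BHL]. The most general targets are those of Hall and Rydh [HR1]: it suffices that $Y$ be quasi-separated with affine stabilizers, and affineness cannot be dropped.

Lurie [L2] proved GAGA for maps to 1-stacks with affine diagonal. Holstein and Porta [HP] proved that $\mathbf{Map}(X,Y)$ commutes with analytification if $Y$ is Tannakian, $\mathrm{QCoh}(Y)=\mathrm{Ind}\,\mathrm{Perf}(Y)$, and $\mathbf{Map}(X,Y)$ is already known to be Artin. Wang [W] treats more general non-archimedean bases under similar hypotheses.

For $n\ge2$, particular targets have been treated. These include the stack of perfect complexes [TVa, HP] and Simpson's *connected* very presentable stacks [S1], which are towers of Eilenberg–MacLane fibrations. The Postnikov truncations of a general Artin stack are not Artin, so Simpson's method does not extend directly. He conjectured that, for every very presentable geometric $n$-stack $Y$ in characteristic zero:

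* $\mathbf{Map}(X/S,Y)$ is locally geometric when $X\to S$ is smooth, or just flat, and projective [S1, Conjecture 1];
* $\mathbf{Map}(X_{dR},Y)$ is geometric, which for him includes finite type, when $X$ is smooth and projective [S1, Conjecture 5].

To my knowledge both conjectures have remained open.

### Results

An *Artin stack* is a filtered union of open substacks, each $n$-geometric for some $n$. It is *quasi-separated* if all its iterated diagonals are quasi-compact.

Fix a base ring $R$, and let $\Sigma$ be the set of primes invertible in $R$. A commutative algebraic group is *almost unipotent* if it is an extension of a finite constant group, whose order is a product of primes in $\Sigma$, by a unipotent group scheme.

**Definition.** An Artin stack $Y\to X$ over $R$ is *admissible* if it is locally of finite presentation and quasi-separated, and at every geometric point of every fibre

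* $\pi_1$ is affine, and
* $\pi_i$ is almost unipotent for all $i\ge2$.

A derived Artin stack is admissible if it is locally almost of finite presentation and its truncation is admissible.

Examples are the targets of [HR1], Simpson's very presentable geometric stacks, Toën's special stacks [T1], and the moduli of objects of [TVa]. Admissible stacks need not be Tannakian: over $\mathbb C$, the stack $K(\mathbb Z/2,2)$ has the same quasi-coherent sheaves as a point.

**Theorem A (algebraicity).** *Let $R$ be quasi-excellent and let $X$ be a proper flat tame Deligne–Mumford stack over $R$, for example a proper flat scheme. Let $Y\to X$ be an admissible derived Artin stack. Then the stack of sections $\mathbf{Sect}(Y/X)$ is a derived Artin stack, locally almost of finite presentation over $R$. It is quasi-separated if $X$ is a projective scheme.*

This applies to $\mathbf{Map}(X,Y)=\mathbf{Sect}(X\times Y/X)$, and proves Simpson's Conjecture 1 in the flat case.

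**Theorem B (formal GAGA).** *Let $R$ be quasi-excellent and $I$-adically complete, $X$ a proper Deligne–Mumford stack over $R$, and $Y\to X$ admissible. Then $Y(X)\simeq\lim_r Y(X/I^r)$.*

**Theorem C (analytic GAGA).** *Let $k$ be $\mathbb C$ or a complete nontrivially valued non-archimedean field. Let $X$ be a proper tame Deligne–Mumford stack and $Y$ an admissible derived Artin stack over $k$. Then*
$$\mathbf{Map}(X,Y)^{an}\longrightarrow\mathbf{AnMap}(X^{an},Y^{an})$$
*is an equivalence of derived analytic stacks.*

**Theorem D (sharpness).** *Let $Y$ be a quasi-separated Artin stack locally of finite type over $\mathbb C$. The following are equivalent.*

1. *$Y$ is admissible.*
2. *$\mathbf{Map}(X,Y)$ is an Artin stack for every proper scheme $X$.*
3. *$Y(X)\simeq Y^{an}(X^{an})$ for every proper scheme $X$.*

*In (2) and (3) it suffices to test $X=E\times E$ for a single elliptic curve $E$.*

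**Theorem E (Simpson's Conjecture 5).** *Let $X$ be a smooth projective variety over an algebraically closed field of characteristic zero, and let $Y$ be admissible and quasi-compact. Then $\mathbf{Map}(X_{dR},Y)$ is a quasi-compact quasi-separated derived Artin stack, locally almost of finite presentation.*

I do not claim sharpness in positive or mixed characteristic. For instance, $\pi_2=\mu_p$ is not treated there.

### Method

No Tannaka duality is used. The core of the proof is an induction on the geometric level $n$ that cycles through five statements:
$$\text{henselian lifting}_{n-1}\Rightarrow\text{Milnor excision}_n\Rightarrow\text{formal gluing}_n\Rightarrow\text{descent}_n\Rightarrow\text{formal GAGA}_n\Rightarrow\text{henselian lifting}_n .$$
The descent statement shows that algebraicity of a formal or analytic map can be tested at geometric points of the source. There the map factors through a residual gerbe, whose Postnikov tower is algebraic.

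Stratification and formal gluing were combined for 1-stacks in [HR1, HR2], and Milnor excision for 1-stacks is in [AHHR]. The rings of Cauchy sequences in §4 adapt an idea of Gabber used in [BČ].

## 2. Preliminaries

All rings are $R$-algebras, and $\Sigma$ stays fixed. Stacks are underived unless called derived. Homotopy sheaves and the truncations $\tau_{\le i}$ refer to the fppf topology. For $Y\to X$ and $T\to X$, we write $Y(T)$ for the space of $X$-maps.

Geometric levels are as in [TVe]. Affine schemes are $(-1)$-geometric, and a fibre product of two affine schemes over an $n$-geometric stack is $(n-1)$-geometric. *Finitely presented* means geometric, locally of finite presentation, quasi-compact and quasi-separated. Geometric stacks take uniformly truncated values, so totalizations of these values are finite limits and commute with filtered colimits.

An admissible stack is a filtered union of finitely presented open substacks. All our sources are quasi-compact, and factoring through an open substack is an open condition on proper families. So it suffices to prove Theorems A–C for finitely presented $Y$.

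For $a,b\in Y(X)$ put $\mathrm{Isom}(a,b)=X\times_{a,Y,b}X$. Its homotopy groups are those of $Y$ shifted down by one. If $Y$ is admissible, then $\mathrm{Isom}(a,b)$ is *strict*, meaning admissible with $\pi_1$ also almost unipotent.

All comparison maps below are compatible with path spaces. This gives the **Isom principle**:

* A comparison map is fully faithful for $Y$ if it is an equivalence for the Isom stacks of $Y$.
* It is an equivalence for $Y$ if it is surjective on $\pi_0$ for $Y$ and for all iterated Isom stacks.

We use the following known results.

**(R1)** Artin stacks are fppf sheaves, and flat finitely presented atlases may be used in place of smooth ones [T2]. In particular, $K(H,m)$ is a smooth Artin stack for $H$ flat and finitely presented and $m\ge1$.

**(R2)** An adic completion of a quasi-excellent ring is quasi-excellent (Gabber, see [KS]), and the completion map is regular. Completion preserves flatness of maps of noetherian rings. A flat local map of noetherian local rings with quasi-excellent source and geometrically regular closed fibre is regular [An]. A regular ring map is a filtered colimit of smooth ones (Popescu [SP, Tag 07GC]).

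**(R3)** Let $\ell\in\Sigma$. For étale $\mathbb Z/\ell$-sheaves, derived direct images along quasi-compact quasi-separated maps commute with regular base change. This follows from (R2) and smooth base change. For a henselian pair $(C,J)$ and a torsion sheaf $\mathcal F$, we have $R\Gamma(C,\mathcal F)\simeq R\Gamma(C/J,\mathcal F)$ [Ga].

**(R4)** Points of smooth affine schemes lift along henselian pairs [El]. Whether $(C,J)$ is henselian depends only on the nonunital ring $J$ [SP, Tag 09XI].

The next lemma is Toën's stratification by gerbes [T1].

**Lemma 2.1.** *Let $Y$ be a nonempty reduced finitely presented stack over a field. After shrinking $Y$ to a nonempty open substack, every $\tau_{\le i}Y$ is a finitely presented Artin stack, $\tau_{\le0}Y$ is an affine scheme, and the $\pi_i$ are flat finitely presented group spaces.*

*Proof.* Suppose $Y$ is $m$-truncated with $m\ge1$. Then $Y^{S^m}\to Y$ is a finitely presented group space, namely $\pi_m$. By generic flatness we may assume it is flat. The map $Y\to\tau_{\le m-1}Y$ is locally $K(\pi_m,m)$. By (R1), an atlas of $Y$ is therefore an atlas of $\tau_{\le m-1}Y$, which is thus reduced and finitely presented. The two stacks have the same open substacks. Continue by induction, and finally shrink the algebraic space $\tau_{\le0}Y$ to an affine scheme. ∎

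By noetherian induction, a finitely presented stack over an algebraically closed field $K$ has a finite stratification by such pieces. Each $y\in Y(K)$ therefore lies in a locally closed *residual gerbe* $\mathcal G_y$ with $\tau_{\le0}\mathcal G_y=\operatorname{Spec}K$, and the $\pi_i(Y,y)$ are algebraic groups.

If $K$ has characteristic zero, admissibility can be tested at $K$-points. Indeed, failure means that the identity component of some $\pi_i$ has a nonzero abelian variety quotient, or that $\pi_i$ contains $\mathbb G_m$ for some $i\ge2$. Both conditions spread out from a geometric point. In particular, Simpson's very presentable geometric stacks are admissible.

**Lemma 2.2.** *Let $I\subset C$ be a finitely generated ideal and $Y$ a geometric stack over $C$. On étale $C$-algebras, $C'\mapsto\lim_rY(C'/I^r)$ is the sheafification of $C'\mapsto Y(\widehat{C'})$. This holds for the étale topology, and also when the covers are the étale maps that are surjective over $V(I)$.*

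*If $C$ is complete noetherian local with maximal ideal $I$, then $Y(C)\simeq\lim_rY(C/I^r)$.*

*Proof.* Take compatible points $y_r\in Y(C'/I^r)$. After passing to a cover, $y_1$ lifts to a smooth affine chart $V\to Y$. By formal smoothness all the $y_r$ lift compatibly, and the lifts define a point of $V(\widehat{C'})$. So the comparison map is locally surjective. The same holds for iterated Isom stacks, which proves the first claim. In the local case finite étale covers suffice, and both functors are already sheaves for these. ∎

## 3. Acyclic covers

Let $X$ be a separated Deligne–Mumford stack that is noetherian or affine. A *cover* of $X$ is a semisimplicial affine scheme $X_\bullet=\operatorname{Spec}B^\bullet$ over $X$ whose face maps and structure maps $c_j:X_j\to X$ are flat.

A *module on $X_\bullet$* is a cartesian system of $B^j$-modules. These form an abelian category. For a stack $Y\to X$ put $Y(X_\bullet)=\lim_jY(X_j)$. A module on $X_\bullet$, or a point of $Y(X_\bullet)$, is *algebraic* if it is pulled back from $X$.

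The cover is *acyclic* if it satisfies the following conditions.

* **(A1)** $R\Gamma(X,M)\simeq\operatorname{Tot}\Gamma(X_\bullet,c^*M)$ for every quasi-coherent sheaf $M$.
* **(A2)** Every submodule of $c^*M$ is $c^*N$ for a quasi-coherent subsheaf $N\subset M$.
* **(A3)** $R\Gamma(X,\mathcal F)\simeq\operatorname{Tot}R\Gamma(X_\bullet,c^*\mathcal F)$ for every étale $\mathbb Z/\ell$-sheaf $\mathcal F$ with $\ell\in\Sigma$.

For noetherian $X$ it suffices to check (A1) and (A2) for coherent $M$, by passing to filtered unions.

The cover is *regular* if $X$ and the $X_j$ are quasi-excellent and the $c_j$ are regular. It is a *GAGA cover* if it is regular, satisfies (A1) and (A3), and $\mathrm{Coh}(X)\simeq\mathrm{Coh}(X_\bullet)$. A GAGA cover is acyclic. We need the weaker notion because it survives localization on $X$.

**Lemma 3.1.** *The base change of a regular acyclic cover along any $g:\operatorname{Spec}A\to X$ is acyclic. It is regular if $g$ is essentially of finite type.*

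*Proof.* The map $g$ is affine. For (A1), apply (A1) to $g_*M$. Taking $A$ to be a field shows that $c_0$ is surjective, so $c^*$ is faithful.

For (A2), a submodule of the pullback of $M$ is $c^*N$ for some $N\subset g_*M$. The map $g_*\mathcal O\otimes N\to g_*M/N$ vanishes after applying $c^*$, so $N$ is a $g_*\mathcal O$-submodule.

For (A3), apply (A3) to $Rg_*\mathcal F$ and use (R3). The last assertion is standard. ∎

**Lemma 3.2.** *Let $B^\bullet$ be a regular acyclic cover of a local ring $(A,\mathfrak m)$. Then its $\mathfrak m$-adic completion $\widehat B^\bullet$ is a regular acyclic cover of $\widehat A$.*

*Proof.* Flatness and regularity follow from (R2), because every maximal ideal of $\widehat B^j$ lies over $\mathfrak m$.

Let $M$ be a finite $\widehat A$-module. Then $M\otimes\widehat B^j=R\lim_r(M/\mathfrak m^r\otimes B^j)$, which gives (A1).

Let $Q^\bullet$ be a quotient of $M\otimes\widehat B^\bullet$. By (A2), $Q^\bullet/\mathfrak m^r=Q_r\otimes B^\bullet$ for a unique quotient $Q_r$ of $M/\mathfrak m^r$. Uniqueness gives $Q_{r+1}/\mathfrak m^r=Q_r$. Hence $Q=\lim Q_r$ is a quotient of $M$ with $Q\otimes\widehat B^\bullet=Q^\bullet$. This gives (A2).

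By (R3), both sides of (A3) are unchanged on reducing modulo $\mathfrak m$, and there Lemma 3.1 applies. ∎

**Lemma 3.3.** *Let $X_\bullet\to X$ be a regular acyclic cover, $X'\subset X$ a square-zero extension, and $Y\to X$ a geometric stack. Then*
$$Y(X)\simeq Y(X')\times_{Y(X'_\bullet)}Y(X_\bullet).$$
*The same holds in the derived setting, provided that $X$ and $X'$ have bounded structure sheaves, the $c_j$ are flat, and the truncated cover is regular and acyclic.*

*Proof.* Let $N$ be the ideal of $X'$. Extensions of $u\in Y(X')$ to $X$ are null-homotopies of an obstruction $u^*\mathbb L_{Y/X}\to N[1]$. Extensions to $X_\bullet$ are null-homotopies of its composite with $N[1]\to\lim_jc_{j*}c_j^*N[1]$. This last map is an equivalence, by (A1) on affine étale charts. ∎

We say that $f\in Y(X_\bullet)$ is *pointwise algebraic* if its base change along every geometric point $\operatorname{Spec}K\to X$ is algebraic.

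**Lemma 3.4.** *Let $X_\bullet\to X$ be a regular acyclic cover and $Y\to X$ admissible and finitely presented. Suppose that $Y$ is strict, or that $X_\bullet$ is a GAGA cover. Then every $f\in Y(X_\bullet)$ is pointwise algebraic.*

*Proof.* **Step 1: sheaves, in the GAGA case.** Every quasi-coherent sheaf $\mathcal E$ on $Y$ is a union of coherent subsheaves. To see this, take an affine atlas $p:V\to Y$, write $p^*\mathcal E=\bigcup\mathcal E_\lambda$ with $\mathcal E_\lambda$ coherent, and intersect $\mathcal E$ with $p_*\mathcal E_\lambda$ inside $p_*p^*\mathcal E$. Hence $f^*\mathcal E$ is algebraic.

Since $Y_K\to Y$ is affine, every quasi-coherent sheaf on $Y_K$ is a quotient of one pulled back from $Y$. By Lemma 3.1 and (A2), its pullback along $f_K$ is also algebraic.

From now on replace $X$ by $\operatorname{Spec}K$. The cover $B^\bullet$ is acyclic.

**Step 2: $f$ factors through a residual gerbe.** By (A2), the inverse image of a closed substack of $Y$ is empty or all of $X_\bullet$. Let $Z$ be a minimal closed substack through which $f$ factors. Every proper closed substack of $Z$ has empty inverse image. So $Z$ is reduced, and $f$ factors through every nonempty open $Z'\subset Z$.

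Choose $Z'$ as in Lemma 2.1. Since $H^0(B^\bullet)=K$, the map from $X_\bullet$ to the affine scheme $\tau_{\le0}Z'$ is constant. Thus $f$ factors through a residual gerbe $\mathcal G=\mathcal G_y$.

**Step 3: $f$ is constant.** An almost unipotent group $H$ has a filtration with quotients $\mathbb G_a$, $\alpha_p$, $\mathbb Z/p$ (with $p=\operatorname{char}K$) and $\mathbb Z/\ell$ (with $\ell\in\Sigma$). Conditions (A1) and (A3), together with the Frobenius and Artin–Schreier sequences, give
$$H^i_{\mathrm{fppf}}(X_\bullet,H)=0\qquad(i>0).\tag{3.1}$$

Let $G=\pi_1(\mathcal G)$. We claim that the $G$-torsor defined by $X_\bullet\to\tau_{\le1}\mathcal G=BG$ is trivial. In the strict case this is (3.1).

In the GAGA case, the coordinate algebra of the torsor is pulled back from a quasi-coherent sheaf on $\mathcal G$. This sheaf extends to $Y$ because $\mathcal G\to Y$ is an immersion. By Step 1, the coordinate algebra is $D\otimes_KB^\bullet$, where $D$ is its algebra of global sections. By faithful flatness, $D$ is nonzero and finitely generated over $K$. A $K$-point of $D$ trivializes the torsor.

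So $f$ lifts to the 1-connected cover of $\mathcal G$. By (3.1) it lifts successively to all higher connected covers, and finally to the point $y$. ∎

**Lemma 3.5.** *Let $\mathcal C$ be a site with binary products and fibre products, in which every cover of an object or of the final presheaf is refined by a single morphism. Let $U\mapsto\operatorname{Spec}\mathcal O(U)$ be a functor from $\mathcal C$ to affine schemes over $X$. Write $Y(\mathcal C)$ for the global sections of the sheafification of $U\mapsto Y(\mathcal O(U))$.*

*Suppose that $Y(X)\simeq Y(\operatorname{Spec}\mathcal O(U_\bullet))$ for every semisimplicial hypercover $U_\bullet$ of the final presheaf, and for every $Y$ in a class of geometric stacks closed under Isom. Then $Y(X)\simeq Y(\mathcal C)$ for $Y$ in this class.*

*Proof.* Let $s\in Y(\mathcal C)$, and let $Q(U)$ be the space of lifts of $s|_U$ to $Y(\mathcal O(U))$. The sheafification of $Q$ is final. We build a hypercover $U_\bullet$ and a point of $\lim Q(U_\bullet)$ by induction.

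Choose a covering object $U_0$ and a point of $Q(U_0)$. The data in degrees $<m$ give a matching object $N_m$ and a map $\partial\Delta^m\to Q(N_m)$. This map extends to $\Delta^m$ over some cover $U_m\to N_m$.

Truncated sheaves satisfy hyperdescent, so $s$ comes from $Y(\operatorname{Spec}\mathcal O(U_\bullet))\simeq Y(X)$. Now apply the Isom principle. ∎

## 4. The induction

In (M), (G) and (H) below, $Y$ is an admissible finitely presented $n$-geometric stack over a quasi-excellent ring $A$, and the other rings are arbitrary $A$-algebras. In (D) and (F), $Y\to X$ is admissible, finitely presented and relatively $n$-geometric.

**Theorem 4.1.** *The following hold for all $n\ge-1$.*

**(M$_n$)** *If $C\to D$ maps an ideal $J$ isomorphically onto an ideal of $D$, then $Y(C)\simeq Y(D)\times_{Y(D/J)}Y(C/J)$.*

**(G$_n$)** *Let $I\subset E$ be an ideal. Assume that $E$ is noetherian, or that $I=(t)$ and $E$ has bounded $t$-power torsion. Let $U$ and $\widehat U$ be the complements of $V(I)$ in $\operatorname{Spec}E$ and $\operatorname{Spec}\widehat E$. Then $Y(E)\simeq Y(\widehat E)\times_{Y(\widehat U)}Y(U)$.*

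**(D$_n$)** *For a regular acyclic cover, $Y(X)\to Y(X_\bullet)$ is fully faithful, and its image consists of the pointwise algebraic maps. By Lemma 3.4, it is an equivalence if $Y$ is strict or the cover is a GAGA cover.*

**(F$_n$)** *Theorem B holds for $Y$, over any complete quasi-excellent $R$-algebra.*

**(H$_n$)** *If $Y$ is smooth over $A$ and $(C,J)$ is a henselian pair, then $Y(C)\to Y(C/J)$ is surjective on $\pi_0$.*

*Proof.* For affine $Y$, (M) holds because $C=D\times_{D/J}C/J$, and (D) follows from (A1) on affine charts. So the five implications below prove the theorem. The first and third are needed only for $n\ge0$.

**(M$_{n-1}$) and (H$_{n-1}$) imply (M$_n$).** Points of $Y$ are defined over finitely generated $A$-algebras, which are quasi-excellent. Hence the induction hypotheses apply to the fibre products formed below. In particular, full faithfulness follows from (M$_{n-1}$) and the Isom principle.

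The hypothesis on $J$ is preserved by flat base change on $C$. Both sides are truncated étale sheaves on $\operatorname{Spec}C$ and commute with filtered colimits. We may therefore assume that $C$ is strictly henselian. If $J=C$, then $D=C$ and there is nothing to prove. Otherwise $(C,J)$ is henselian, and by (R4) so is $(D,J)$.

Take $y_D\in Y(D)$ and $y_0\in Y(C/J)$ with an identification over $D/J$. Let $V\to Y$ be an affine atlas, and lift $y_0$ to $V(C/J)$. The stack $P=V\times_{Y,y_D}\operatorname{Spec}D$ is smooth, admissible and $(n-1)$-geometric. The lift of $y_0$ defines a point of $P(D/J)$, and this point lifts to $P(D)$ by (H$_{n-1}$). So the given datum comes from $V(D)\times_{V(D/J)}V(C/J)=V(C)$.

**(M$_n$) implies (G$_n$).** First let $I=(t)$. Let $S_N(E)$ be the ring of $t$-adic Cauchy sequences $(e_m)_{m\ge N}$ in $E$, and put $S(E)=\operatorname{colim}_NS_N(E)$. The limit map $S(E)\to\widehat E$ is surjective. Its kernel $J$ consists of the germs of null sequences.

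Multiplication by $t$ is surjective on $J$. It is also injective: if $t^c$ kills the $t$-power torsion of $E$, then $t^cE$ is $t$-torsion free. So $S(E)\to S(E)[1/t]$ maps $J$ isomorphically onto an ideal, and (M$_n$) applies. The same is true for $\widehat E$, which also has bounded torsion.

Fix $g\in Y(E[1/t])$. For an $E$-algebra $C$, let $\Phi(C)$ be the fibre of $Y(C)\to Y(C[1/t])$ over $g$. The functor $\Phi$ commutes with filtered colimits, and (M$_n$) gives
$$\Phi(S(E))\xrightarrow{\ \sim\ }\Phi(\widehat E)\xleftarrow{\ \sim\ }\Phi(S(\widehat E)).$$
We must show that $\Phi(E)\simeq\Phi(\widehat E)$. The two properties just stated pass to the functor of paths between two points of $\Phi(E)$. So it suffices to deduce from them surjectivity on $\pi_0$.

Let $x\in\Phi(\widehat E)$, and lift it to $\tilde x\in\Phi(S_N(E))$. In $\Phi(S(\widehat E))$, compare the image of $\tilde x$ with the image of $x$ under the map given by constant sequences. Both map to $x$, so they are equivalent. They are then equivalent in $\Phi(S_{N'}(\widehat E))$ for some $N'\ge N$. Evaluating sequences at the index $N'$ shows that $x$ comes from $\Phi(E)$.

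Now let $E$ be noetherian. Completing along one generator of $I$ at a time, it suffices to prove the assertion with $\widehat E$ replaced by the $t$-adic completion $E'$, where $t\in I$. For $s\in E$, the rings $E[1/s]$ and $E'[1/s]$ have the same $t$-adic completion. The principal case and Zariski descent therefore give
$$Y(W)\simeq Y(W_{E'})\times_{Y(W_{E'}[1/t])}Y(W[1/t])$$
for every open $W\subset\operatorname{Spec}E$. Apply this to $W=\operatorname{Spec}E$ and to $W=U$, which have the same $W[1/t]$, and cancel cartesian squares.

**(G$_n$), (D$_{n-1}$) and (F$_{n-1}$) imply (D$_n$).** Isom stacks are strict, so (D$_{n-1}$) gives full faithfulness for every regular acyclic cover. By Lemma 3.1 and (R1), algebraicity of $f\in Y(X_\bullet)$ is then fppf local on $X$.

Let $f$ be pointwise algebraic. We may assume that $X=\operatorname{Spec}A$. There is a largest open subset over which $f$ is algebraic. Suppose its complement is nonempty, and localize at a generic point of the complement. The functors $Y(-)$ and $Y(B^\bullet\otimes_A-)$ commute with filtered colimits, so algebraicity over this local ring would spread out and give a contradiction. We may thus assume that $(A,\mathfrak m)$ is local and that $f$ is algebraic over the punctured spectrum $U$.

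The map $f$ is algebraic over an algebraic closure of $A/\mathfrak m$. It is therefore algebraic over a finite extension, and hence over $A/\mathfrak m$. By Lemma 3.3 it is algebraic over every $A/\mathfrak m^r$. These algebraizations are compatible by full faithfulness, so by Lemma 2.2 they come from a point $y\in Y(\widehat A)$.

By (F$_{n-1}$) and the Isom principle, each map $Y(\widehat B^j)\to\lim_rY(B^j/\mathfrak m^r)$ is fully faithful. So is their limit over $j$. Hence $y$ and $f$ have the same image in $Y(\widehat B^\bullet)$.

Finally, (G$_n$) gives
$$Y(A)=Y(\widehat A)\times_{Y(\widehat U)}Y(U),\qquad Y(B^\bullet)=Y(\widehat B^\bullet)\times_{Y(\widehat U_\bullet)}Y(U_\bullet),$$
where $U_\bullet$ and $\widehat U_\bullet$ are the inverse images of $U$. The three maps between corresponding factors are fully faithful, by Lemmas 3.1 and 3.2. Both components of $f$ are algebraic, and therefore so is their identification. Thus $f$ is algebraic.

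**(D$_n$) implies (F$_n$).** Let $\mathcal C$ be the category of affine schemes $W$ étale over $X$. Its covers are the maps that are surjective over $X/I$. Let $\mathcal O(W)$ be the $I$-adic completion of the coordinate ring of $W$. By Lemma 2.2, $Y(\mathcal C)=\lim_rY(X/I^r)$.

By Lemma 3.5, it suffices to show that $X_\bullet=\operatorname{Spec}\mathcal O(W_\bullet)$ is a GAGA cover for every hypercover $W_\bullet$. It is a regular cover by (R2). Modulo $I^r$ it is an étale hypercover of $X/I^r$. Hence
$$\mathrm{Coh}(X_\bullet)=\lim_r\mathrm{Coh}(X/I^r)=\mathrm{Coh}(X)$$
by Grothendieck's existence theorem, and (A1) is the theorem on formal functions. By (R3) and proper base change, both sides of (A3) equal $R\Gamma(X/I,\mathcal F)$. For these classical theorems on proper stacks, see [O2, O3].

**(F$_n$) implies (H$_n$).** A point of $Y(C/J)$ comes from $Y(C_0/J_0)$, where $C_0\subset C$ is a finitely generated $A$-subalgebra and $J_0=J\cap C_0$. By formal smoothness and (F$_n$), it lifts to the $J_0$-adic completion $\widehat{C_0}$. By (R2), this lift is defined over a smooth $C_0$-algebra $D$ with a map $D\to\widehat{C_0}$. By (R4), the composite $D\to\widehat{C_0}\to C_0/J_0\to C/J$ lifts to $C$. This gives the required point of $Y(C)$. ∎

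In particular, Theorem B is proved.

## 5. Proof of Theorem A

### Representability

We use the Artin–Lurie criterion [L1, Theorem 7.1.6], see also [Pr]. Let $R$ be a noetherian G-ring. A functor $M$ on simplicial commutative $R$-algebras is a derived geometric stack, locally almost of finite presentation, if it satisfies the following conditions.

1. It is an étale sheaf, nilcomplete and infinitesimally cohesive.
2. It is uniformly truncated on discrete rings, and commutes with filtered colimits of $m$-truncated rings for every $m$.
3. It has a cotangent complex.
4. $M(A)\simeq\lim_r M(A/\mathfrak m^r)$ for every discrete complete noetherian local $R$-algebra $A$.

Take $M(A)=Y(X_A)$. This is the limit of the spaces $Y(W_A)$ over affine schemes $W$ étale over $X$, and these are flat over $R$. So (1) is inherited from $Y$. So is (2), by using an affine étale hypercover of $X$. Condition (4) is Theorem B.

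For (3), let $\pi:X_A\to\operatorname{Spec}A$ be the projection. Since $X$ is tame, $\mathrm{QCoh}(X_A)$ is compactly generated by perfect complexes [HR3]. Since $X$ is also proper and flat, $\pi_*$ preserves perfect complexes. Hence $\pi^*$ has a left adjoint $\pi_+$, compatible with base change and given on perfect complexes by $\pi_+P=(\pi_*P^\vee)^\vee$. It preserves connectivity because $\pi^*$ is $t$-exact. The cotangent complex of $M$ at $u\in Y(X_A)$ is $\pi_+u^*\mathbb L_{Y/X}$.

### Quasi-separatedness

**Proposition 5.1.** *Let $X$ be projective over a quasi-excellent ring $R$. Let $Y\to X$ be admissible and finitely presented, and let $Z=\mathrm{Isom}(a,b)$ with $a,b\in Y(X)$. If $C=\prod_iK_i$ is a product of algebraically closed fields over $R$, then $Z(X_C)\simeq\prod_iZ(X_{K_i})$.*

This finishes the proof of Theorem A. Choose geometric points representing all points of $\mathbf{Sect}(Z/X)$. By the proposition they come from a single map out of $\operatorname{Spec}C$, so $\mathbf{Sect}(Z/X)$ is quasi-compact. Every iterated diagonal of $M$ takes this form after base change to an affine scheme of finite type.

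*Proof.* Call a map $F\to G$ of functors on $R$-algebras *good* if
$$F(C)\simeq G(C)\times_{\prod G(K_i)}\textstyle\prod F(K_i).$$
Call $F$ good if $F\to*$ is good. Good maps are stable under composition, base change, limits and retracts.

The local rings of $C$ are algebraically closed fields. So all $C$-modules are flat, and étale covers of $\operatorname{Spec}C$ split. For $X'$ projective over $R$ and $\mathcal F$ a constructible sheaf on $X'$,
$$E\mapsto R\Gamma(X'_E,\mathcal O(d))\quad\text{and}\quad E\mapsto R\Gamma(X'_E,\mathcal F)\quad\text{are good.}\tag{5.1}$$
Indeed, over $C$ the first is a perfect complex compatible with base change. By proper base change and finiteness, the second is the cohomology of a constructible complex on $\operatorname{Spec}C$. Its cohomology sheaves are finite and constant on the pieces of a finite partition of the index set.

We argue by noetherian induction on closed subschemes of $X$.

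**Step 1: the nonreduced case.** Let $X'\subsetneq X$ have square-zero ideal, and let $J_E$ be the ideal of $X'_E$ in $X_E$. By obstruction theory, it suffices to show that
$$R\mathrm{Hom}(L,J_C)\simeq\textstyle\prod_i R\mathrm{Hom}(L_{K_i},J_{K_i})$$
for every quasi-coherent complex $L$ on $X'_C$. The sheaves $\mathcal O(d)$ generate, so this follows from (5.1) for $X$ and $X'$. From now on assume that $X$ is reduced and nonempty.

**Step 2: the generic structure of $Z$.** A geometric generic fibre of $Z$ is empty or is the loop stack of a residual gerbe. In either case its $\tau_{\le0}$ is an affine scheme, hence a fibre of a map of affine spaces. Each higher Postnikov stage of a loop stack is a torsor under some $K(H,m)$, so it is the fibre of a map to $K(H,m+1)$. Here $H$ is almost unipotent. Filtering $H$ as in Lemma 3.4, we see that this fibre of $Z$ is built by finite limits from the stacks $K(\mathbb G_a,m)$ and $K(\mathbb Z/\ell,m)$ with $\ell\in\Sigma$.

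This description spreads out to a finite flat cover $U'$ of a nonempty affine open $U=\{t\ne0\}$, where $t\in\Gamma(X,\mathcal O(d))$. By fppf descent, $Z_U$ is a finite limit of Weil restrictions along the terms $p:U''\to U$ of the Čech nerve. For $H=\mathbb G_a$ or $\mathbb Z/\ell$ we have $p_*K(H,m)=K(p_*H,m)$.

Thus $Z_U$ is built by finite limits and retracts from *basic* stacks $K(H,m)$, where $H$ is $\mathbb G_a$ or a constructible $\mathbb Z/\ell$-sheaf on $U$.

**Step 3: gluing.** By generic flatness and noetherian induction on $R$, a single power of $t$ kills the $t$-power torsion on all fibres of $X$. It therefore does so on $X_C$.

For a stack $T$ over $U$, let $T^\circ(E)$ be the global sections on $X_E$ of the étale sheafification of
$$W\longmapsto T\big(\Gamma(W,\mathcal O)^\wedge_t[1/t]\big).$$
There is a natural map $\rho_T:T(U_E)\to T^\circ(E)$, and $T\mapsto\rho_T$ preserves finite limits.

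Now let $T$ be admissible and finitely presented over all of $X$. Put $\widehat T(E)=\lim_rT(V(t^r)_E)$. Sheafifying the squares (G$_n$) and using Lemma 2.2 gives, for $E=C$ and $E=K_i$,
$$T(X_E)\simeq\widehat T(E)\times_{T^\circ(E)}T(U_E).\tag{5.2}$$
The functor $\widehat Z$ is good by noetherian induction. So it suffices to prove that $\rho_Z$ is good. By Step 2, it suffices to prove this for basic stacks.

**Step 4: basic stacks.** Extend $H$ to $X$, either as $\mathbb G_a$ or by zero, and put $T_m=K(H,m)$. By (5.1), the functors $E\mapsto T_m(X_E)$ and $\widehat T_m$ are good. By (5.2), the fibre $F_m$ of $\rho_{T_m}$ over the base point is then good. Finally, $\rho_{T_m}=\Omega\rho_{T_{m+1}}$ is a base change of $*\to F_{m+1}$, so it is good. ∎

## 6. Proof of Theorem C

Write $M=\mathbf{Map}(X,Y)$, which is Artin by Theorem A. For a derived Artin stack $T$, the analytification $T^{an}$ is the sheafification of $S\mapsto T(\Gamma(S,\mathcal O^{alg}))$ on derived Stein or affinoid spaces [HP, §3.2].

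Derived analytic Artin stacks take Postnikov towers to limits [PY2, Theorem 7.1], and $X^{an}\times S\to S$ is flat. So it suffices to test the comparison map on spaces $S$ with bounded structure sheaf. In each of the two settings we define a ring $A$, a ringed topos $\mathcal X$ over $X_A$, and a site $\mathcal C$.

**The non-archimedean case.** Let $S$ be affinoid. Put $A=\Gamma(S,\mathcal O^{alg})$ and $\mathcal X=X^{an}\times S$. Objects of $\mathcal C$ are pairs $(W,U)$, with $W$ an affine scheme étale over $X$ and $U$ an affinoid étale over $W^{an}\times S$. Covers are the morphisms that give étale covers of $U$.

**The complex case.** Fix $s\in S$. Put $A=\mathcal O^{alg}_{S,s}$ and $\mathcal X=X^{an}\times\{s\}$, with the structure sheaf restricted from $X^{an}\times S$. Objects of $\mathcal C$ are pairs $(W,U)$, with $W$ as before and $U\subset W^{an}\times\{s\}$ a semianalytic Stein compact. Here $\mathcal O(U)$ is the ring of germs along $U$ of functions on $W^{an}\times S$. Covers are the morphisms that are surjective on $U$.

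In both cases we claim that
$$Y(X_A)\simeq\Gamma(\mathcal X,Y^{an}).\tag{6.1}$$
In the non-archimedean case this implies the theorem directly. In the complex case, compactness of $X^{an}$ identifies (6.1) with the comparison map on stalks at $s$. Both stacks restrict to truncated sheaves on $S$, so this again suffices.

The site $\mathcal C$ is of the kind considered in Lemma 3.5, and $\Gamma(\mathcal X,Y^{an})=Y(\mathcal C)$. In the non-archimedean case this is étale descent. In the complex case, $U\mapsto\Gamma(U,Y^{an})$ is a sheaf on $\mathcal C$ with the required global sections, by descent along proper surjections. The map $Y(\mathcal O(U))\to\Gamma(U,Y^{an})$ becomes an equivalence in the colimit over small compact neighbourhoods of any point of $U$. Finitely many such neighbourhoods cover $U$, so this map is a local equivalence on $\mathcal C$.

Suppose first that $A$ is discrete. We use the following known facts.

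**(a)** The ring $\mathcal O(U)$ is excellent. Its maximal ideals correspond to the classical points of $U$, with the same completed local rings. Coherent sheaves on $U$ are acyclic and correspond to finite $\mathcal O(U)$-modules. For affinoids these are theorems of Tate and Kiehl. For Stein compacts see [Fr] and [AT, Appendix B].

**(b)** For every torsion étale sheaf $\mathcal F$ on $\operatorname{Spec}\mathcal O(U)$,
$$R\Gamma(\operatorname{Spec}\mathcal O(U),\mathcal F)\simeq R\Gamma(U,\mathcal F^{an}).$$
This is due to Huber and Hansen for affinoids [Ha], and to Benoist for Stein compacts [Be].

**(c)** Pullback gives $\mathrm{Coh}(X_A)\simeq\mathrm{Coh}(\mathcal X)$ and preserves coherent cohomology. This is relative GAGA; see [PY1, §7] and the proof of [HP, Theorem 5.5].

**(d)** Pullback along $\mathcal X\to X_A$ preserves the cohomology of $\mathbb Z/\ell$-sheaves. Over $\mathbb C$, this is proper base change over the henselian ring $A$, followed by Artin's comparison theorem. In the non-archimedean case, it is [Hu, Theorem 3.7.2] together with (b) for $S$. The stack case follows by descent along a finite cover by a scheme.

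Let $U_\bullet$ be a hypercover in $\mathcal C$, and put $X_\bullet=\operatorname{Spec}\mathcal O(U_\bullet)$. By (a), the face maps and the maps $\operatorname{Spec}\mathcal O(U)\to W_A$ induce finite étale maps on completed local rings at closed points. So they are flat, and by excellence they are regular.

By (a), (b) and descent, the coherent sheaves, coherent cohomology and $\mathbb Z/\ell$-cohomology of $X_\bullet$ are those of $\mathcal X$. By (c) and (d), $X_\bullet\to X_A$ is a GAGA cover. Theorem 4.1 now gives $T(X_A)\simeq T(X_\bullet)$ for every admissible finitely presented $T\to X_A$.

For general bounded $A$, the derived schemes $X_j$ are flat over $X_A$. Induction along the Postnikov tower of $A$, using Lemma 3.3, extends the last equivalence to derived $T$. The proof of Lemma 3.5 applies unchanged to uniformly bounded derived rings, and gives (6.1). ∎

## 7. Proof of Theorem D

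Theorems A and C show that (1) implies (2) and (3). For the converses, consider two properties of a stack $T$, each required for both $X=E$ and $X=E^2$:

* **(an)** $T(X)\simeq T^{an}(X^{an})$;
* **(fo)** $T(X_{\mathbb C[[t]]})\simeq\lim_rT(X_{\mathbb C[t]/t^r})$.

The curve $E$ is a retract of $E^2$. So condition (3) for $E^2$ gives (an) for $Y$. By Lemma 2.2, condition (2) for $E^2$ gives (fo) for $Y$.

Both properties hold for admissible stacks and pass to fibre products. They also pass to locally closed substacks. Indeed, a locally closed subscheme of $X$ through which $X^{an}$ factors is all of $X$. Likewise, a locally closed subscheme of $X_{\mathbb C[[t]]}$ containing all thickenings of the special fibre is the whole scheme.

**Reduction.** Suppose that $Y$ has one of the two properties and is not admissible. By §2, it has a non-admissible residual gerbe $\mathcal G$ over $\mathbb C$. Let $i$ be the least index at which admissibility fails.

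The stack $\tau_{<i}\mathcal G$ is admissible, so we may replace $\mathcal G$ by the fibre of $\mathcal G\to\tau_{<i}\mathcal G$. Next take the fibre of the map to $K(\pi_0(\pi_i),i)$. We may thus assume that $G=\pi_i$ is connected.

Taking loop stacks, we obtain an $(m-1)$-connected stack $T$ with the same property and with $\pi_m(T)=G$. There is a surjection $q:G\to Q$ of one of two kinds:

* if $G$ is not affine, then $m=1$ and $Q$ is a nonzero abelian variety;
* if $G$ is affine, then $m=2$ and $Q=\mathbb G_m$.

In both cases $H^m_{\text{ét}}(-,Q)$ is torsion on regular noetherian $\mathbb C$-schemes, by [Ra, XIII 2.6] and [Gr]. Let $X=E^m$. Choose $0\ne\alpha\in H^m(X,\mathcal O)$ and $v\in\operatorname{Lie}G$ with $dq(v)\ne0$.

**Property (fo) fails.** The tangent complex $\mathbb T$ of $T$ at the base point has cohomology $\operatorname{Lie}\pi_j$ in degree $-j$, for $j\ge m$. Since $\dim X=m$, the complex $R\Gamma(X,\mathcal O)\otimes\mathbb T$ has $H^1=0$ and $H^0=H^m(X,\mathcal O)\otimes\operatorname{Lie}G$.

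So the first-order deformation $\alpha\otimes v$ of the constant map extends to all orders. Property (fo) would then produce a class in $H^m(X_{\mathbb C[[t]]},Q)$ whose reduction modulo $t^2$ is $\alpha\otimes dq(v)$. This reduction is not torsion, a contradiction.

**Property (an) fails.** For $z\in\mathbb C$, let $\xi_z\in H^m(X^{an},G)$ be the image of $z\alpha$ under the holomorphic homomorphism $\mathbb C\to G$, $x\mapsto\exp(xv)$. By the exponential sequence of $Q$, the class $q(\xi_z)$ is torsion for only countably many $z$.

We claim that each $\xi_z$ lifts to a map $X^{an}\to T^{an}$. The obstructions lie in $H^{j+1}(X^{an},\pi_j)$ for $j>m$, with twisted coefficients when $m=1$. These groups vanish if $j+1>2m$.

The only remaining case is $m=2$ and $j=3$. The exponential sequence shows that the identity component of $\pi_3$ has vanishing $H^4$. So the obstruction is detected in $H^4(X^{an},\pi_0(\pi_3))$. The classes $\xi_z$ come from a single class on $X^{an}\times\mathbb C$, so this topological obstruction is independent of $z$. It vanishes for $z=0$, which proves the claim.

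Property (an) would now make every $q(\xi_z)$ algebraic, hence torsion. This is a contradiction. ∎

## 8. Proof of Theorem E

We may assume that $X$ is connected.

**Algebraicity.** We use the Hodge filtration on $X_{dR}$, in the spirit of [GR]. Let $J_j$ be the ideal of the small diagonal in $X^{j+1}$, and let $D_r^j=V(J_j^r)$. Since $X$ is smooth, $X_{dR}=\operatorname{colim}_{r,j}D_r^j$. Hence
$$\mathbf{Map}(X_{dR},Y)=\lim_rM_r,\qquad M_r=\operatorname{Tot}\mathbf{Map}(D_r^\bullet,Y),\qquad M_1=\mathbf{Map}(X,Y).$$

The inclusion $D_r^\bullet\subset D_{r+1}^\bullet$ is a square-zero extension by the cosimplicial $\mathcal O_X$-module $\mathrm{Sym}^r(J_\bullet/J_\bullet^2)$. The totalization of $J_\bullet/J_\bullet^2$ is $\Omega^1_X[-1]$. In characteristic zero, the totalization of its $r$-th symmetric power is therefore $\Omega_X^r[-r]$.

So $M_{r+1}\to M_r$ is the derived zero locus of a section of the stack whose fibre over an $A$-point is
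$$\operatorname{Map}\big(u^*\mathbb L_Y,\ \Omega_X^r\otimes A[1-r]\big)=\operatorname{Map}_A\big(\pi_+(u^*\mathbb L_Y\otimes\wedge^rT_X)[r-1],\ A\big).$$
Here $u:X_A\to Y$ is the underlying map. The complex on the right is almost perfect, so $M_{r+1}\to M_r$ is geometric, almost of finite presentation, quasi-compact and quasi-separated. It is an equivalence for $r>\dim X$. By Theorem A, $\mathbf{Map}(X_{dR},Y)$ is a quasi-separated derived Artin stack, locally almost of finite presentation.

**Quasi-compactness.** Write $\mathcal M(Y)$ for the underived truncation of $\mathbf{Map}(X_{dR},Y)$.

Over a field $K$, a closed substack of $X_{dR,K}$ is given by an ideal stable under vector fields. It is therefore empty or everything. So each geometric point of $\mathcal M(Y)$ factors through one stratum of a finite stratification as in Lemma 2.1. We may assume that $Y$ is such a stratum, with $S=\tau_{\le0}Y$ affine.

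We have $\mathcal M(S)=S$. By noetherian induction, we may base change along any map $S'\to S$ of finite type whose image contains a nonempty open set. Spreading out from a geometric generic point, we may thus assume the following.

* The map $Y\to S$ has a section.
* The group $G=\pi_1$ is a smooth closed subgroup of $GL_{N,S}$.
* The quotient $GL_{N,S}/G$ is equivariantly immersed in $\mathbb P(V)_S$ for a representation $V$ of $GL_N$ (Chevalley).
* For $i\ge2$, the group $\pi_i$ is a product of a vector group and a finite constant group.

Consider the chain
$$Y\to\cdots\to\tau_{\le2}Y\to BG\to[\mathbb P(V)/GL_N]\times S\to BGL_N\times S.$$
The stack $\mathcal M(BGL_N)$ of flat bundles is of finite type [S2, §6]. It remains to show that $\mathcal M$ takes each arrow to a quasi-compact map.

For the last arrow, the fibres parametrize horizontal line subbundles of a flat bundle. These have the Hilbert polynomial of $\mathcal O_X$, so they form a subscheme of a single projective Quot scheme.

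The preceding arrow is an immersion. Since the $D_r^j$ are proper, $\mathcal M$ takes it to an immersion, which is quasi-compact because its target is locally noetherian.

Finally consider $\tau_{\le i}Y\to\tau_{\le i-1}Y$ with $i\ge2$. Lifts are null-homotopies of a class of degree $i+1$ with coefficients in a twisted form of $\pi_i$. This form is the sum of a flat vector bundle and a finite local system. The cohomology of the first is a perfect complex on the base, and that of the second is a constructible complex. Both commute with base change. So the stack of null-homotopies is finitely presented, and in particular quasi-compact. ∎
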